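\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{array,booktabs,tabularx}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\renewcommand{\paragraph}[1]{%
  \par\addvspace{0.6\baselineskip}\noindent\textbf{#1}\enspace\ignorespaces}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

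\title[The critical Sobolev space for horizontal viscosity]
{Ill-posedness and solvability at the critical Sobolev regularity for the
three-dimensional Navier--Stokes system with horizontal viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The three-dimensional incompressible Navier--Stokes system without vertical
viscosity is well posed in $H^{0,s}$ for $s>1/2$ and in the critical Besov
space with summation index one. We settle the remaining Sobolev endpoint: the
system is ill posed in $H^{0,1/2}$. The same holds in the Fujita--Kato space
$H^{1/2}$ and for every Besov summation index larger than one. Arbitrarily
small smooth data generate global solutions with arbitrarily large critical
norm. There are small $H^{1/2}$ data whose unique Leray solution lies outside
$H^{0,1/2}$ throughout a prescribed interval $(0,T]$, and a generic datum
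admits no solution that is bounded in $H^{0,1/2}$ near the initial time.
Solvability is restored when the vertical supremum of the datum is square
integrable in the horizontal variables. If this mixed norm is small, the
solution is global, however large the vertical derivatives of the datum are.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The model and the endpoint problem}

We ask whether half a vertical derivative in $L^2$ suffices to solve the
equations of an incompressible fluid whose viscosity acts only horizontally.
We prove that it does not, even for small data, and that a bound on the
vertical supremum of the datum repairs the failure. The model comes from
geophysical flows, in which the vertical eddy viscosity is much smaller than
the horizontal one; see \cite{CDGG,Pedlosky}.

Write $x=(x_h,x_3)\in\R^2\times\R$ and $\Delta_h=\pa_1^2+\pa_2^2$. With unit
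horizontal viscosity, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
 &u_t+u\cdot\nabla u+\nabla p=\Delta_hu,\\
 &\Div u=0,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
The dissipation controls $\nabla_hu$. It also controls the full gradient of
$u_3$, because
\begin{equation}\label{eq:div}
 \pa_3u_3=-\Div_hu_h .
\end{equation}
Any vertical regularity of $u_h$ must come from the datum, and it is measured
in the spaces $H^{0,s}=H^s(\R_{x_3};L^2(\R^2_{x_h}))$. The scaling
$u\mapsto\lambda u(\lambda^2t,\lambda x)$ makes $s=1/2$ critical.

\subsection{Related work}

For full viscosity, Fujita and Kato \cite{FujitaKato} proved well-posedness in
$H^{1/2}$, locally in time for large data and globally for small data. For
\eqref{eq:NS}, Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}
constructed solutions in $H^{0,s}$, $s>1/2$, and Iftimie \cite{Iftimie} proved
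their uniqueness. Paicu \cite{Paicu} reached the critical regularity in the
space $\cB_1$ defined in \eqref{eq:besov}, in which the vertical dyadic blocks
are summed in $\ell^1$. Continuous dependence in that space was recently proved
by Burq, Liu and Zhang \cite{BurqLiuZhang}. The space $H^{0,1/2}$ corresponds
to summation in $\ell^2$. Uniqueness is known there \cite{Paicu}, whereas
solvability has remained open; the question is recorded by Fujii and Li
\cite[Section~1]{FujiiLi}. Theorems~\ref{thm:inflation} and \ref{thm:loss}
answer it in the negative. They show that neither the condition $s>1/2$ nor
the summation index one can be relaxed.

The global theory has been extended to data with horizontal oscillations by
Chemin and Zhang \cite{CheminZhang}, to a large third component by Paicu and
Zhang \cite{PaicuZhang}, and to data that vary slowly in $x_3$ by Liu, Paicu
and Zhang \cite{LiuPaicuZhang} and by Gallagher and Yotopoulos
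\cite{GallagherYotopoulos}. In each of these results, the condition for global
existence involves at least half a vertical derivative of the horizontal
velocity. The condition in Theorem~\ref{thm:solvability} involves no
derivative.

Ill-posedness at an endpoint is known for the fully viscous system in
$\dot B^{-1}_{\infty,\infty}$ \cite{BourgainPavlovic} and for the Euler
equations in borderline Sobolev spaces \cite{BourgainLi}. Bardos and Titi
\cite{BardosTiti} obtained loss of H\"older regularity for the Euler equations
from the shear flows of DiPerna and Majda \cite{DiPernaMajda}. Sobolev
thresholds for fractional horizontal dissipation are studied in
\cite{FengWangWu}.

Our method builds on the work of Feng, Hong, Wang and Wu \cite{FHWW} on decay
rates for a compressible gas with horizontal shear viscosity. We take three
ideas from it. The first is to place a thin shear layer on the reflection plane
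of a broader flow \cite[Appendix~B]{FHWW}. The second is to pass from a family
of examples to one datum by translations and Baire's theorem
\cite[Appendix~A]{FHWW}. The third is to keep $u_3\pa_3$ in the evolution and
follow vertical characteristics along horizontal Gaussian paths
\cite[Section~6]{FHWW}. That paper concerns small $H^2$ solutions and does not
address critical regularity.

\subsection{Function spaces and classes of solutions}

Let $(\Delta_j)_{j\in\mathbb Z}$ be a homogeneous Littlewood--Paley
decomposition in $x_3$. Its symbols are even, take values in $[0,1]$, and are
supported in $2^{j-1}\le|\xi_3|\le2^{j+1}$. Put $S_j=\sum_{k\le j}\Delta_k$.
For $f\in L^2(\R^3)$ and $1\le q\le\infty$, set
\begin{equation}\label{eq:besov}
 \ell_j(f)=2^{j/2}\|\Delta_jf\|_2,\qquad
 \|f\|_{\cB_q}=\|(\ell_j(f))_j\|_{\ell^q(\mathbb Z)} .
\end{equation}
Thus $H^{0,1/2}=L^2\cap\cB_2$. The isotropic inhomogeneous Besov spaces satisfy
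\[
 B^{1/2}_{2,q}(\R^3)\subset L^2\cap\cB_q\subset L^2\cap\cB_\infty,
 \qquad B^{1/2}_{2,2}=H^{1/2}.
\]
In a mixed norm $L^p_hL^r_3$, the vertical norm is taken first. In particular,
\[
 \|f\|_{L^2_hL^\infty_3}=\|f^*\|_{L^2(\R^2)},\qquad
 f^*(x_h)=\operatorname*{ess\,sup}_{x_3}|f(x_h,x_3)| .
\]
We write $P_t=e^{t\Delta_h}$ and denote the Leray projection by $\mathbb P$.

A \emph{smooth solution} on $[0,T]$ belongs to $C^1([0,T];H^m)$ for every $m$,
and a smooth datum belongs to every $H^m$. A \emph{weak solution} is a
divergence-free field $u\in C_w([0,T];L^2)$ with $\nabla_hu\in L^2(0,T;L^2)$
that satisfies $u(0)=u_0$ and $u_t+\mathbb P\Div(u\otimes u)=\Delta_hu$ in
distributions. It is a \emph{Leray solution} if
\begin{equation}\label{eq:energy}
 \|u(t)\|_2^2+2\int_0^t\|\nabla_hu\|_2^2\dd s\le\|u_0\|_2^2,
 \qquad 0\le t\le T.
\end{equation}
All data are divergence free. The results are arranged as follows.
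\begin{center}\small
\begin{tabularx}{\linewidth}{@{}p{.33\linewidth}X@{}}
\toprule
Class of data & Conclusion\\ \midrule
Small in $H^{1/2}$ or $H^{0,1/2}$ & Norm inflation and loss of regularity occur
(Theorems~\ref{thm:inflation} and \ref{thm:loss}).\\
Generic in $H^{1/2}$ or $H^{0,1/2}$ & No solution is bounded in $H^{0,1/2}$
(Theorem~\ref{thm:loss}).\\
$H^{0,1/2}\cap L^2_hL^\infty_3$ & There is a unique local solution, global if
the second norm is small (Theorem~\ref{thm:solvability}).\\
\bottomrule
\end{tabularx}
\end{center}

\subsection{Ill-posedness at the endpoint}

We measure the data in the isotropic norm and the solutions in the weakest of
the norms \eqref{eq:besov}. The case $q=2$ therefore covers both $H^{1/2}$ and
$H^{0,1/2}$.

\begin{theorem}[Norm inflation]\label{thm:inflation}
Let $1<q\le\infty$ and $0<\delta<1$. There is a Schwartz datum with
$\|u_0\|_{B^{1/2}_{2,q}}\le\delta$ whose smooth solution is global and satisfies
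\[
 \|u(t)\|_{\cB_\infty}\ge1/\delta\qquad\text{for all }\delta\le t\le1/\delta .
\]
\end{theorem}

Superposition of these solutions gives data for which the Cauchy problem has no
solution in the critical space.

\begin{theorem}[Loss of regularity and nonexistence]\label{thm:loss}
Let $1<q<\infty$.

\smallskip\noindent\textup{(i) Instantaneous loss.}
For all $T,\delta>0$ there is a datum with $\|u_0\|_{B^{1/2}_{2,q}}\le\delta$
that has exactly one Leray solution on each interval $[0,T']$, $0<T'\le T$.
This solution satisfies
\[
 \|u(t)\|_{\cB_\infty}=\infty\qquad\text{for every }0<t\le T.
\]

\noindent\textup{(ii) Generic nonexistence.}
Let $\mathcal E$ be the space of divergence-free fields in $B^{1/2}_{2,q}$ or in
$L^2\cap\cB_q$. For all $u_0$ in a dense $G_\delta$ subset of $\mathcal E$, and
all $T'>0$, there is no Leray solution in $L^\infty(0,T';\cB_\infty)$.

\smallskip\noindent\textup{(iii) The Sobolev endpoint.}
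For the data in \textup{(i)} and \textup{(ii)}, there is no weak solution in
$L^\infty(0,T';H^{0,1/2})$ for any $T'>0$, with or without the energy
inequality.
\end{theorem}

These theorems do not assert blow-up from smooth data. Nor do they decide
whether every $H^{0,1/2}$ datum has a Leray solution of lower regularity.

\subsection{Solvability under a vertical supremum bound}

The examples above are large in $L^2_hL^\infty_3$. The next theorem shows that
this is unavoidable.

\begin{theorem}[Local and global solvability]\label{thm:solvability}
There are absolute constants $c_0,C>0$ with the following property. Let $s>0$
and $u_0\in H^{0,s}\cap L^2_hL^\infty_3$. For some $T>0$ depending only on the
function $u_0^*$, there is a Leray solution with
\begin{equation}\label{eq:class}
 u\in C([0,T];H^{0,s}),\qquad \nabla_hu\in L^2(0,T;H^{0,s}).
\end{equation}
It satisfies
\begin{gather}
 \sup_{0<t\le T}\Bigl(\|u(t)\|_{L^2_hL^\infty_3}^2+t\|u(t)\|_\infty^2\Bigr)
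 +\int_0^T\|u\|_\infty^2\dd t\le C\|u_0\|_{L^2_hL^\infty_3}^2,
 \label{eq:main-sup}\\
 \sup_{0\le t\le T}\|u(t)\|_{H^{0,s}}^2
 +\int_0^T\|\nabla_hu\|_{H^{0,s}}^2\dd t\le C_s\|u_0\|_{H^{0,s}}^2 .
 \label{eq:main-sob}
\end{gather}
The solution is unique in the class \eqref{eq:class} if $s\ge1/2$, and it is
smooth if $u_0$ is smooth. If $\|u_0\|_{L^2_hL^\infty_3}\le c_0$, it is global,
and these conclusions hold for every $T$.
\end{theorem}

Since $\|f\|_{L^2_hL^\infty_3}\le C\|f\|_{\cB_1}$, the theorem applies to the
finite-energy data of \cite{Paicu}. It also gives global solutions for
\[
 u_0=\chi(x_3)\sin(nx_3)\,(-\pa_2\varphi,\pa_1\varphi,0)(x_h),
\]
where $\chi,\varphi$ are test functions and $\varphi$ is small independently of
$n$. The norms \eqref{eq:besov} of these data grow like $n^{1/2}$.

\subsection{Main difficulties and proof ideas}

\paragraph{The growth mechanism.}
For any profiles $\psi$ and $\zeta$, the viscous version
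\[
 u=\bigl(e^{-t}\psi(x_3)\sin(x_2-t\zeta(x_3)),\ \zeta(x_3),\ 0\bigr)
\]
of the shear flow in \cite{DiPernaMajda,BardosTiti} solves \eqref{eq:NS} with
$p=0$. To first order in $\zeta$, its first component contains the product
$\psi\zeta$. This is the lift-up effect \cite{EllingsenPalm}. Since
$H^{1/2}(\R)$ is not an algebra, the product can be much larger than its
factors. These flows have infinite energy, and they must be localized.

\paragraph{Uniform control of the localization error.}
We localize in $x_1$ at a large scale $L$. To compensate for the resulting
large horizontal norm, $\psi$ is spread over $N$ vertical scales, with $N$
chosen after $L$. The error $r$ must therefore be estimated uniformly in $N$,
although its equation contains $r_3\pa_3U$, where $U$ is the approximate
solution. Reflection symmetry and \eqref{eq:div} bound $r_3/x_3$ by the
dissipation. The remaining coefficient $x_3\pa_3U$ is insensitive to the
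thickness of the layer.

\paragraph{The pressure along characteristics.}
In Theorem~\ref{thm:solvability}, the term $u_3\pa_3u_h$ cannot be treated as a
source. We include it in backward characteristics driven by a horizontal
Brownian motion; see also \cite{ConstantinIyer}. A vertical displacement does
not change $u_0^*$, so the main difficulty is the integral of $\nabla_hp$ along
a path. Horizontal heat smoothing alone fails to bound it by a logarithm. We
gain a power of the time step because the horizontal velocity along the path is
a martingale up to that same integral. The gain is extracted by freezing the
drift, as in \cite{FournierPrintems}, and summing over dyadic time steps, as in
stochastic sewing \cite{Le}. A time-weighted iteration in the spirit of
\cite{Kato} then closes the estimate.

\paragraph{Organization of the paper.}
Section~\ref{sec:energy} collects the energy estimates.
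Theorems~\ref{thm:inflation} and \ref{thm:loss} are proved in
Sections~\ref{sec:inflation} and \ref{sec:loss}. Section~\ref{sec:paths}
estimates the pressure along characteristics, and
Section~\ref{sec:solvability} proves Theorem~\ref{thm:solvability}.
Appendix~\ref{app:comparison} treats the energy equality and the comparison of
solutions.

\section{Anisotropic energy estimates}\label{sec:energy}

\subsection{Continuation of smooth solutions}

We use the standard inequalities
\begin{equation}\label{eq:aniso}
\begin{gathered}
 \|f\|_{L^4_hL^2_3}^2\le C\|f\|_2\|\nabla_hf\|_2,\qquad
 \|f\|_{L^2_hL^\infty_3}^2\le C\|f\|_2\|\pa_3f\|_2,\\
 \|f\|_\infty^2\le C\|\nabla f\|_2\|\nabla_h\nabla f\|_2 .
\end{gathered}
\end{equation}
The first two follow from Ladyzhenskaya's inequality and the one-dimensional
Sobolev inequality. For the third, apply Cauchy--Schwarz on the Fourier side
with $\int|\xi|^{-2}(\lambda^2+|\xi_h|^2)^{-1}\dd\xi=C/\lambda$, and optimize
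in $\lambda$.

By the classical energy method \cite[Chapter~3]{MajdaBertozzi}, a smooth datum
has a unique smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$,
then $\int_0^{T_*}\|\nabla u\|_\infty\dd t=\infty$. The horizontal viscosity
only adds a nonnegative term in that argument.

\begin{lemma}[Continuation criteria]\label{lem:continuation}
If $T_*<\infty$, then neither $\|u\|_\infty$ nor
$\|\nabla_hu\|_{L^2_hL^\infty_3}$ belongs to $L^2(0,T_*)$.
\end{lemma}

\begin{proof}
Suppose that one of them does. Put $e_m=\|\nabla^mu\|_2$ and
$d_m=\|\nabla_h\nabla^mu\|_2$. By \eqref{eq:div}, the sum
$\sum\pa_ku_i\,\pa_iu_l\,\pa_ku_l$ is a combination of products in which one
factor is an entry of $\nabla_hu$. We may estimate this factor in
$L^2_hL^\infty_3$, or integrate its derivative by parts. Hence
\[
 \tfrac12(e_1^2)'+d_1^2\le
 C\min\bigl\{\|u\|_\infty,\|\nabla_hu\|_{L^2_hL^\infty_3}\bigr\}e_1d_1 ,
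\]
so $e_1\in L^\infty(0,T_*)$ and $d_1\in L^2(0,T_*)$. At second order,
\eqref{eq:div} and \eqref{eq:aniso} give
\[
 \tfrac12(e_2^2)'+d_2^2
 \le C\int\bigl(|\nabla_hu||\nabla^2u|+|\nabla\nabla_hu||\nabla u|\bigr)
 |\nabla^2u|\dd x\le C(e_1d_1)^{1/2}e_2d_2 .
\]
Here the factors containing $\nabla_h$ are placed in $L^2_hL^\infty_3$. Thus
$e_2\in L^\infty(0,T_*)$ and $d_2\in L^2(0,T_*)$. Since
$\|\nabla u\|_\infty^2\le Ce_2d_2$, the solution continues beyond $T_*$, a
contradiction.
\end{proof}

\subsection{Dyadic estimates for the transport term}

For a time interval $I$, define
\begin{align*}
 \mathsf x_j(f)&=\|\Delta_jf\|_{L^\infty(I;L^2)}
          +\|\nabla_h\Delta_jf\|_{L^2(I;L^2)},&
 \|f\|_{X(I)}&=\sum_j2^{j/2}\mathsf x_j(f),\\
 \mathsf y_j(f)&=\|\Delta_jf\|_{L^4(I;L^4_hL^2_3)}
          +\|\nabla_h\Delta_jf\|_{L^2(I;L^2)},&
 \|f\|_{Y(I)}&=\sum_j2^{j/2}\mathsf y_j(f).
\end{align*}
By \eqref{eq:aniso}, $\mathsf y_j\le C\mathsf x_j$. Bernstein's inequality in
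$x_3$ gives
\begin{equation}\label{eq:bernstein}
 \|f\|_{L^4(I;L^4_hL^\infty_3)}+\|\nabla_hf\|_{L^2(I;L^2_hL^\infty_3)}
 \le C\|f\|_{Y(I)} .
\end{equation}
Part (ii) of the next lemma is a form of the basic estimate of
\cite{Paicu,CheminZhang}. We prove both parts from one decomposition.

\begin{lemma}[Localized energy estimates]\label{lem:dyadic}
Let $b,r\in C^1(I;H^m)$ for all $m$ be divergence free, where $I=[t_0,t_1]$.
Put $J_j=\ip{\Delta_j(b\cdot\nabla r)}{\Delta_jr}$.

\smallskip\noindent\textup{(i)} If $b=r=u$, then
\[
 |J_j|\le C\|u\|_\infty\sum_{k\ge j-3}
 \bigl(\|\Delta_ku\|_2\|\nabla_h\Delta_ju\|_2
       +\|\nabla_h\Delta_ku\|_2\|\Delta_ju\|_2\bigr).
\]

\noindent\textup{(ii)} If $r_t+\mathbb P(b\cdot\nabla r)-\Delta_hr=\mathbb P\Phi$,
then, with an absolute constant,
\[
 \|r\|_{X(I)}\le C\bigl(\|r(t_0)\|_{\cB_1}+\|\Phi\|_{L^1(I;\cB_1)}
 +\|b\|_{Y(I)}\|r\|_{X(I)}\bigr).
\]
\end{lemma}

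\begin{proof}
\emph{Step 1. Decomposition.}
Set $b^\flat=S_{j-4}b$, $\tilde r=\sum_{|k-j|\le2}\Delta_kr$ and
$\rho=\Delta_j^2r$. Comparing Fourier supports, we find $J_j=J^1+J^2+J^3+J^4$,
where
\begin{align*}
 J^1&=\langle b_h^\flat\cdot\nabla_h\tilde r,\rho\rangle,&
 J^2&=\langle\Delta_j(b_3^\flat\pa_3\tilde r),\Delta_jr\rangle,\\
 J^3&=\sum_{k\ge j-3}\ip{\Delta_kb_h\cdot\nabla_hS_{k+5}r}{\rho},&
 J^4&=\sum_{k\ge j-3}\ip{\Delta_kb_3\,\pa_3S_{k+5}r}{\rho}.
\end{align*}
Let $\varphi_j$ be the kernel of $\Delta_j$. Commute $\Delta_j$ with
$b_3^\flat$, and use Taylor's formula and \eqref{eq:div}. The result is
\[
\begin{aligned}
 J^2={}&\frac12\int\Div_hb_h^\flat\,|\Delta_jr|^2\dd x\\
 &+\int_0^1\!\!\int_\R y\varphi_j(y)
 \bigl\langle\Div_hb_h^\flat(\cdot-\theta ye_3)\,
 \pa_3\tilde r(\cdot-ye_3),\Delta_jr\bigr\rangle\dd y\dd\theta .
\end{aligned}
\]
The bound $\int|y\varphi_j|\dd y\le C2^{-j}$ compensates for the derivative on
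$\tilde r$. In $J^4$, the derivative on $S_{k+5}r$ costs $C2^k$, while
\eqref{eq:div} gives $\|\Delta_kb_3\|_2\le C2^{-k}\|\nabla_h\Delta_kb\|_2$.
After these reductions, each term contains exactly one derivative, and it is
horizontal.

\step{Step 2. Proof of \textup{(i)}.}
In $J^2$ and $J^3$, integrate by parts to move the horizontal derivative off
$b^\flat$ and $S_{k+5}r$, respectively. In all four terms, place the factor
$b^\flat$ or $S_{k+5}r$ in $L^\infty$ and the other two factors in $L^2$.

\step{Step 3. Proof of \textup{(ii)}.}
In the variables $(t,x_h)$, place the differentiated factor in $L^2$ and the
other two in $L^4$. In $x_3$, place $b^\flat$ or $S_{k+5}r$ in $L^\infty$ and
the other two factors in $L^2$. By \eqref{eq:bernstein},
\[
 \int_I|J_j|\dd t\le C\mathsf x_j(r)K_j,\qquad
 K_j=\sum_{k\ge j-3}\bigl(\|b\|_{Y(I)}\mathsf y_k(r)
                    +\|r\|_{Y(I)}\mathsf y_k(b)\bigr).
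\]
The $L^2$ energy identity for $\Delta_jr$ now gives
\[
 \mathsf x_j(r)\le C\bigl(\|\Delta_jr(t_0)\|_2
 +\|\Delta_j\Phi\|_{L^1(I;L^2)}+K_j\bigr).
\]
Multiply by $2^{j/2}$ and sum over $j$.
\end{proof}

\subsection{Products and a Hardy inequality}

For a function $\zeta$ on $\R$, write
$[\zeta]_q=\|\zeta\|_{\dot B^{1/2}_{2,q}(\R)}$, defined with the blocks
$\Delta_j$. This norm is invariant under dyadic dilations.

\begin{lemma}[Scale-invariant estimates]\label{lem:hardy}
Let $\zeta\in C_c^\infty(\R)$, let $W=W(x_h)$, and let $1\le q\le\infty$. Then
\begin{gather}
 \|\zeta W\|_{\cB_q}=[\zeta]_q\|W\|_2,\qquad
 \|\zeta W\|_{B^{1/2}_{2,q}}\le C[\zeta]_q\|W\|_2+C\|\zeta\|_2\|W\|_{H^1},
 \label{eq:tensor}\\
 \|\zeta Wf\|_{\cB_1}\le C[\zeta]_1\|W\|_\infty\|f\|_{\cB_1},\qquad
 [\zeta^2]_1\le C[\zeta]_1^2 .
 \label{eq:product}
\end{gather}
If $r$ is smooth and divergence free, and $r_3=0$ on $\{x_3=0\}$, then
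\begin{equation}\label{eq:hardy}
 \|r_3/x_3\|_{\cB_1}\le C\|\nabla_hr\|_{\cB_1}.
\end{equation}
\end{lemma}

\begin{proof}
The identity in \eqref{eq:tensor} is immediate. For the other assertions we use
the description of Besov norms by differences \cite[Chapter~2]{BCD}. The
inequality in \eqref{eq:tensor} follows by splitting a translation into its
vertical and horizontal parts. With $D_yf=f(\cdot+ye_3)-f$, we have
\[
 \|f\|_{\cB_1}\simeq\int_0^\infty\|D_yf\|_2\,y^{-3/2}\dd y .
\]
Moreover,
$\|D_y(\zeta f)\|_2\le\|\zeta\|_\infty\|D_yf\|_2
+\|D_y\zeta\|_2\|f\|_{L^2_hL^\infty_3}$. Together with Bernstein's inequality,
this proves the first bound in \eqref{eq:product}; the second is proved in the
same way. Finally, the displayed integral is invariant under all vertical
dilations, and \eqref{eq:div} gives
\[
 r_3(x)/x_3=-\int_0^1(\Div_hr_h)(x_h,\theta x_3)\dd\theta .
\]
Minkowski's inequality yields \eqref{eq:hardy}.
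\end{proof}

\section{Norm inflation}\label{sec:inflation}

The construction has four parameters, chosen in the order $a,A,L,N$. The first
two are the amplitudes of a thin layer and of a background shear. The third is
a length in the $x_1$ direction, and the fourth is the number of vertical
scales in the background. In this section, $C$ may depend on $a$, $A$ and the
fixed profiles, but not on $L\ge1$ or $N\ge1$.

\subsection{The approximate solution}

Fix nonzero Schwartz functions $f_0,g_0$ on $\R$ whose Fourier transforms are
even, nonnegative, and supported in $\{3\le|\xi|\le4\}$ and
$\{1\le|\xi|\le2\}$, respectively. Define functions of $(t,x_2)$ by
\[
 f=e^{t\pa_2^2}f_0,\qquad g=e^{t\pa_2^2}g_0,\qquad
 h_t-\pa_2^2h=-g\,\pa_2^2f,\quad h(0)=0 .
\]
The Fourier transform of $-g\,\pa_2^2f$ is nonnegative, nonzero, and supported
in $\{1\le|\xi|\le6\}$. Consequently,
\begin{equation}\label{eq:profiles}
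 \|(f,g,h)(t)\|_{H^m(\R)}\le C_me^{-t}\quad(m\ge0),\qquad
 \|h(t)\|_2>0\quad(t>0).
\end{equation}

Fix an even function $\chi\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$, and
a nonzero odd function $\gamma\in C_c^\infty((-1,1))$. With $\phi=\chi(x_1/L)$,
introduce the horizontal fields
\[
 V=A\,(\phi\,\pa_2f,\ -f\,\pa_1\phi),\qquad
 \beta=aL^{-1/2}\,(A\phi^2h,\ \phi g).
\]
They satisfy
\begin{equation}\label{eq:liftup}
 \Div_hV=0,\qquad(\pa_t-\pa_2^2)V=0,\qquad
 (\pa_t-\pa_2^2)\beta+(\beta_2\pa_2V_1,0)=0 .
\end{equation}
The vertical profile of the background and the layer variable are
\[
 \psi(x_3)=\frac1N\sum_{n=N+1}^{2N}\chi(2^nx_3),\qquad
 \eps=4^{-N},\qquad Z=x_3/\eps .
\]
Note that $\psi=1$ on a neighborhood of the support of $\gamma(Z)$. We have
$2^{j/2}\|\Delta_j\chi(2^n\cdot)\|_2=c_{j-n}$ for a fixed summable sequence
$(c_j)$, and the same is true for the profile $z\chi'(z)$. Young's inequality
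for sequences gives
\begin{equation}\label{eq:psi}
 [\psi]_q+[x_3\psi']_q\le CN^{1/q-1}\quad(1\le q\le\infty),\qquad
 \|\psi\|_2\le C2^{-N/2}.
\end{equation}

The approximate solution is
\begin{equation}\label{eq:ansatz}
 U=(\psi V,0)+\widetilde U,\qquad
 \widetilde U=\bigl(\gamma'(Z)\beta,\ -\eps\gamma(Z)\Div_h\beta\bigr).
\end{equation}
Both summands are divergence free. Their horizontal components are even in
$x_3$, and their third components are odd.

\begin{lemma}[Residual estimate]\label{lem:residual}
The residual $F=U_t-\Delta_hU+U\cdot\nabla U$ satisfies
\[
 \|F\|_{L^1(0,\infty;\cB_1)}\le C(L^{-1/2}+\eps).
\]
\end{lemma}

\begin{proof}
Using \eqref{eq:liftup} and the fact that $\psi=1$ in the layer, we compute
\begin{align*}
 F_h={}&-\psi\,\pa_1^2V+\psi^2\,V\cdot\nabla_hV\\
 &+\gamma'(Z)\bigl[-\pa_1^2\beta+V\cdot\nabla_h\beta+\beta_1\pa_1V
                  +(0,\beta_2\pa_2V_2)\bigr]\\
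 &+\gamma'(Z)^2\,\beta\cdot\nabla_h\beta
   -(\gamma\gamma'')(Z)\,(\Div_h\beta)\beta .
\end{align*}
Every term contains a derivative $\pa_1$, a factor $V_2$, or two factors
$\beta$. Each of these contributes $L^{-1}$. All terms are supported in
$|x_1|\le2L$, so \eqref{eq:profiles} bounds their horizontal factors by
$CL^{-1/2}e^{-t}$ in $L^2(\R^2)$. By \eqref{eq:psi}, \eqref{eq:product} and
dilation invariance, the vertical factors are bounded in the norm $[\cdot]_1$.

The third component is
\[
 F_3=-\eps\gamma(Z)(\pa_t-\Delta_h+V\cdot\nabla_h)\Div_h\beta
 +\eps(\gamma\gamma')(Z)\bigl[(\Div_h\beta)^2
                      -\beta\cdot\nabla_h\Div_h\beta\bigr].
\]
Its horizontal factors are bounded by $Ce^{-t}$ in $L^2(\R^2)$. The lemma now
follows from \eqref{eq:tensor}.
\end{proof}

\subsection{Stability uniformly in the number of scales}

\begin{lemma}[Global error estimate]\label{lem:error}
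If $L^{-1/2}+\eps$ is sufficiently small in terms of $a$ and $A$, then the
smooth solution with datum $U(0)$ is global, and
\[
 \sup_{t\ge0}\|u(t)-U(t)\|_{\cB_1}\le C(L^{-1/2}+\eps).
\]
\end{lemma}

\begin{proof}
Uniqueness preserves the reflection symmetry of the datum. Hence $r=u-U$
satisfies $r_3=0$ on $\{x_3=0\}$, and $r(0)=0$. It solves the equation in
Lemma~\ref{lem:dyadic}(ii) with
\[
 b=\widetilde U+r,\qquad
 \Phi=-F-\psi V\cdot\nabla_hr-r_h\cdot\nabla_hU-\frac{r_3}{x_3}\,x_3\pa_3U .
\]
The entries of $\psi V$, $\nabla_hU$ and $x_3\pa_3U$ are sums of at most two
products $\zeta(x_3)W(t,x_h)$ with $[\zeta]_1\le C$ and
$\|W(t)\|_\infty\le Ce^{-t}$. Therefore \eqref{eq:product} and \eqref{eq:hardy}
give
\[
 \|\Phi\|_{\cB_1}\le\|F\|_{\cB_1}
 +Ce^{-t}\bigl(\|r\|_{\cB_1}+\|\nabla_hr\|_{\cB_1}\bigr).
\]
Put $\eta(I)=\|e^{-t}\|_{L^1(I)}+\|e^{-t}\|_{L^2(I)}+\|e^{-t}\|_{L^4(I)}$.
Since $\|\beta(t)\|_{H^2(\R^2)}\le Ce^{-t}$, we also have
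$\|\widetilde U\|_{Y(I)}\le C\eta(I)$. For $I=[t_0,t_1]\subset[0,T_*)$,
Lemma~\ref{lem:dyadic}(ii) yields
\[
 \|r\|_{X(I)}\le C_0\bigl(\|r(t_0)\|_{\cB_1}+\|F\|_{L^1(0,\infty;\cB_1)}
 +\|r\|_{X(I)}^2\bigr)+C\eta(I)\|r\|_{X(I)},
\]
where $C_0\ge1$ is absolute.

Divide $[0,\infty)$ into finitely many intervals on which $C\eta\le1/2$. The
partition does not depend on $L$ or $N$. The function
$t_1\mapsto\|r\|_{X([t_0,t_1])}$ is continuous and tends to
$\|r(t_0)\|_{\cB_1}$ as $t_1\downarrow t_0$. Within one interval of the
partition, a continuity argument therefore gives
\[
 \|r\|_{X(I)}\le4C_0\bigl(\|r(t_0)\|_{\cB_1}+\|F\|_{L^1(0,\infty;\cB_1)}\bigr),
\]
provided the bracket is smaller than $(16C_0^2)^{-1}$. By
Lemma~\ref{lem:residual} and induction over the partition,
$\|r\|_{X([0,T_*))}\le C(L^{-1/2}+\eps)$ when $L^{-1/2}+\eps$ is small enough.

By \eqref{eq:bernstein} and \eqref{eq:ansatz}, it follows that
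$\nabla_hu\in L^2(0,T_*;L^2_hL^\infty_3)$. Lemma~\ref{lem:continuation} gives
$T_*=\infty$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:inflation}}

We prove a slightly stronger statement, which is needed in
Section~\ref{sec:loss}.

\begin{proposition}[Inflation in one dyadic block]\label{prop:bubble}
Let $1<q\le\infty$, $0<\delta<1$ and $\eta>0$. There are a global smooth
solution with Schwartz datum and an integer $j$ such that
\[
 \|u_0\|_{B^{1/2}_{2,q}}\le\delta,\qquad\|u_0\|_2\le\eta,\qquad
 \ell_j(u(t))\ge1/\delta\quad\text{for }\delta\le t\le1/\delta .
\]
\end{proposition}

\begin{proof}
Take $u_0=U(0)$. Since $h(0)=0$, the field
$\beta(0)=aL^{-1/2}(0,\phi g_0)$ does not depend on $A$. For fixed $a,A,L$,
\eqref{eq:tensor} and \eqref{eq:psi} show that
\[
 \limsup_{N\to\infty}\|u_0\|_{B^{1/2}_{2,q}}\le C_1a,\qquad
 \lim_{N\to\infty}\|u_0\|_2=0,
\]
where $C_1$ depends only on $q$ and the fixed profiles. This is the only place
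where $q>1$ is used. Choose $a=\delta/(2C_1)$.

Fix $j_0$ with $\Delta_{j_0}\gamma'\ne0$, and put $j=j_0+2N$. Then
\[
 \ell_j\bigl(\gamma'(Z)\beta_1(t)\bigr)=c_1aA\|h(t)\|_2,\qquad
 c_1=2^{j_0/2}\|\Delta_{j_0}\gamma'\|_2\|\chi^2\|_2>0 .
\]
By \eqref{eq:psi}, $\ell_j(\psi V_1)\le CL^{1/2}/N$. Lemma~\ref{lem:error}
gives
\[
 \ell_j(u(t))\ge c_1aA\|h(t)\|_2-C\bigl(L^{1/2}/N+L^{-1/2}+\eps\bigr).
\]
By \eqref{eq:profiles} and continuity, we can choose $A$ so that the first term
is at least $1+1/\delta$ on $[\delta,1/\delta]$. We then choose $L$ large, and
finally $N$ large.
\end{proof}

\section{Loss of regularity and generic nonexistence}\label{sec:loss}

The solutions of Proposition~\ref{prop:bubble} can be added to any smooth flow
by placing them far away.

\begin{lemma}[Inflation near a smooth solution]\label{lem:insert}
Let $1<q<\infty$, let $U$ be a smooth solution on $[0,T]$, and let
$0<\delta<\min\{1,T\}$ and $\eta>0$. There are a smooth solution $U'$ on
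$[0,T]$ and an integer $j$ such that
\begin{gather*}
 \|U'(0)-U(0)\|_{B^{1/2}_{2,q}}\le\delta,\qquad\|U'(0)-U(0)\|_2\le\eta,\\
 \ell_j(U'(t))\ge1/\delta\qquad\text{for }\delta\le t\le T .
\end{gather*}
\end{lemma}

\begin{proof}
Choose $\delta'>0$ with
$1/\delta'\ge T+1+1/\delta+\sup_{[0,T]}\|U(t)\|_{\cB_\infty}$. Let $W$ and $j$
be given by Proposition~\ref{prop:bubble} with parameters $\delta'$ and $\eta$.
By Lemma~\ref{lem:separation}, for large $|y|$ the datum $U(0)+W(0,\cdot-y)$
has a smooth solution $U'$ on $[0,T]$ with
$\|U'-U-W(\cdot-y)\|_{\cB_\infty}\le1$. Since $\ell_j$ is a
translation-invariant seminorm, $U'$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loss}]
\emph{Step 1. The datum in \textup{(i)}.}
We may assume that $\delta<\min\{1,T\}$. Put $\delta_n=2^{-n}\delta$,
$u^{(0)}=0$ and $\rho_0=1$. Given $u^{(0)},\dots,u^{(n-1)}$, apply
Lemma~\ref{lem:insert} to $u^{(n-1)}$ with parameters $\delta_n$ and
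$\eta_n=2^{-n}\min_{k<n}\rho_k$. This gives a smooth solution $u^{(n)}$ on
$[0,T]$ and an integer $j_n$. Set
\[
 \rho_n=(1+2^{j_n/2})^{-1}
 \exp\Bigl(-\int_0^T\|\nabla u^{(n)}\|_\infty\dd t\Bigr).
\]
The data $u^{(n)}(0)$ converge in $B^{1/2}_{2,q}$ to a field $u_0$ of norm at
most $\delta$. Both $u_0$ and the data $u^{(m)}(0)$ with $m>n$ lie within
distance $2^{-n}\rho_n$ of $u^{(n)}(0)$ in $L^2$.

\step{Step 2. Existence, uniqueness and loss.}
By Lemma~\ref{lem:weakstrong}, $(u^{(n)})$ is a Cauchy sequence in
$C([0,T];L^2)$, and $(\nabla_hu^{(n)})$ is a Cauchy sequence in
$L^2(0,T;L^2)$. The limit is a Leray solution with datum $u_0$. By the same
lemma, every Leray solution $u$ on $[0,T']$ with this datum satisfies
\[
 \|u(t)-u^{(n)}(t)\|_2\le2^{-n}(1+2^{j_n/2})^{-1},\qquad0\le t\le T' .
\]
This proves uniqueness. It also gives $\ell_{j_n}(u(t))\ge1/\delta_n-1$ for
$\delta_n\le t\le T$. Letting $n\to\infty$ proves (i).

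\step{Step 3. Generic data.}
Let $\mathcal F_n\subset\mathcal E$ be the set of data that have a Leray
solution on $[0,1/n]$ with $\|u(t)\|_{\cB_\infty}\le n$ at all times. By weak
continuity, a bound in $\cB_\infty$ at almost every time holds at every time.
In view of Baire's theorem, it suffices to prove that each $\mathcal F_n$ is
nowhere dense.

Smooth data are dense in $\mathcal E$, because $q<\infty$. A smooth datum has a
smooth solution $U$ on some interval $[0,T]$ with $T\le1/n$. By
Lemma~\ref{lem:insert}, there is a smooth solution $U'$ on $[0,T]$ whose datum
is arbitrarily close to $U(0)$ in $\mathcal E$, and which satisfies
$\ell_j(U'(T))\ge n+2$ for some $j$. By Lemma~\ref{lem:weakstrong}, every Leray
solution on $[0,T]$ whose datum is close enough to $U'(0)$ in $L^2$ satisfies
$\ell_j(u(T))\ge n+1$. Hence a neighborhood of $U'(0)$ in $\mathcal E$ is
disjoint from $\mathcal F_n$. This proves (ii).

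\step{Step 4. Weak solutions.}
By Lemma~\ref{lem:equality}, a weak solution in $L^\infty(0,T';H^{0,1/2})$ is a
Leray solution. Thus (iii) follows from (i) and (ii).
\end{proof}

\section{The pressure along stochastic characteristics}\label{sec:paths}

In this section and the next, $u=(v,w)$ is a smooth solution, with $v=u_h$ and
$w=u_3$. The constants $C$ are absolute.

\subsection{Characteristics and a local majorant}

Let $B$ be a standard two-dimensional Brownian motion with filtration
$(\mathcal G_s)$. For a point $(\bar t,x)$, define
\begin{equation}\label{eq:sde}
 X_s=x-\int_0^su(\bar t-s',X_{s'})\dd s'+\sqrt2\,(B_s,0),\qquad0\le s\le\bar t .
\end{equation}
The drift is bounded and Lipschitz, so $X$ is a well-defined Markov process.
It\^o's formula and the horizontal momentum equation give, for
$0\le\sigma\le\bar t$,
\begin{equation}\label{eq:ito}
\begin{gathered}
 v(\bar t,x)=\E\,v(\bar t-\sigma,X_\sigma)-R(\bar t,x,\sigma),\\
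 R(\bar t,x,\sigma)=\E\int_0^\sigma\nabla_hp(\bar t-s,X_s)\dd s .
\end{gathered}
\end{equation}

We shall bound $R$ by a horizontal average of the squared velocity. For
$y\in\R^2$, set
\begin{equation}\label{eq:majorant}
\begin{gathered}
 m_t(y)=\sup\bigl\{|u(s,x)|:\ t/4\le s\le t,\ |x_h-y|\le\sqrt t,\
                                   x_3\in\R\bigr\},\\
 \omega_t=\kappa_t*m_t^2,\qquad\kappa_t(y)=t^{-1}(1+|y|/\sqrt t)^{-3}.
\end{gathered}
\end{equation}
By scaling, it is enough to work at $t=1$. For the rest of this section, we
write $\omega=\omega_1$ and assume that
\begin{equation}\label{eq:unit}
 |u|\le1\quad\text{on }[1/4,1]\times\R^3 .
\end{equation}
On this set, $m_1\ge|u(t,x)|$ in the unit disc centered at $x_h$. Together with
elementary properties of $\kappa_1$, this gives
\begin{equation}\label{eq:weight}
 |u(t,x)|^2\le C\omega(x_h),\quad\ \omega\le C,\quad\
 \omega(y)\le(1+|y-y'|)^3\omega(y'),\quad\ \kappa_1*\omega\le C\omega .
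\end{equation}
The third property and Gaussian decay imply that, for $0\le\theta\le2$,
$0\le n\le2$ and $0<\tau\le2$,
\begin{equation}\label{eq:gauss}
 |f|\le\omega^\theta\quad\Longrightarrow\quad
 |\nabla_h^nP_\tau f|\le C\tau^{-n/2}\omega^\theta .
\end{equation}

\subsection{Regularity of the pressure and the third component}

Put $T_{il}=\pa_i\pa_l(-\Delta)^{-1}$. Substituting $\pa_3^2=\Delta-\Delta_h$
in the formula $p=\sum_{i,l}T_{il}(u_iu_l)$, we obtain
\begin{equation}\label{eq:pressure}
 p=\Pi-w^2,\qquad\Pi=\sum_{i=1}^2\sum_{l=1}^3T_{il}Q_{il},
\end{equation}
where $Q_{il}=v_iv_l-\delta_{il}w^2$ for $l\le2$, and $Q_{i3}=2v_iw$. Each term
of $\Pi$ contains a horizontal derivative. The third momentum equation becomes
\begin{equation}\label{eq:w}
 w_t-\Delta_hw=G:=-\Div_h(vw)-\pa_3\Pi .
\end{equation}

\begin{lemma}[Weighted H\"older estimates]\label{lem:holder}
Assume \eqref{eq:unit}. For $t,t'\in[1/2,1]$, $0<\tau\le1$ and $|x-x'|\le1$,
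\begin{gather}
 |P_\tau G(t,x)|+|P_\tau\nabla_hp(t,x)|\le C\tau^{-1/2}\omega(x_h),
 \label{eq:size}\\
 |w(t,x)-w(t',x')|\le C\bigl(|t-t'|^{1/2}+|x-x'|^{1/2}\bigr)\omega(x_h)^{1/2},
 \label{eq:wholder}\\
 \begin{aligned}
 &|P_\tau\nabla_hp(t,x)-P_\tau\nabla_hp(t,x')|\\
 &\qquad\le C\bigl(\tau^{-15/16}|x-x'|^{7/8}+\tau^{-1/2}|x-x'|^{1/2}\bigr)
 \omega(x_h).
 \end{aligned}
 \label{eq:pholder}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. The nonlocal terms.}
Let $Q$ belong to every $H^m$ and satisfy $|Q|\le\omega$. For $i\le2$ and
$l\le3$, write
\[
 H=P_\tau\nabla_hT_{il}Q=\int_0^\infty H_\rho\dd\rho,\qquad
 H_\rho=\nabla_h\pa_i\pa_lP_{\tau+\rho}e^{\rho\pa_3^2}Q .
\]
The kernel of $\nabla_h\pa_iP_{\tau+\rho}$ is bounded by
$C(\tau+\rho+|y|^2)^{-2}$. Each further derivative, horizontal or vertical,
costs at most $C\rho^{-1/2}$. Hence
\[
 |H_\rho(x)|+\rho^{1/2}|\nabla H_\rho(x)|
 \le C\rho^{-1/2}\int_{\R^2}
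 \frac{\omega(x_h-y)}{(\tau+\rho+|y|^2)^2}\dd y .
\]
By \eqref{eq:weight}, the right side changes by a bounded factor along the
segment from $x$ to $x'$. Thus $|H_\rho(x)-H_\rho(x')|$ is bounded by the same
expression times $C(|x-x'|\rho^{-1/2})^{7/8}$. For $\theta\in\{0,7/8\}$,
\[
 \int_0^\infty\!\!\int_{\R^2}
 \frac{\rho^{-(1+\theta)/2}\,\omega(x_h-y)}{(\tau+\rho+|y|^2)^2}\dd y\dd\rho
 =C\int_{\R^2}\frac{\omega(x_h-y)\dd y}{(\tau+|y|^2)^{(3+\theta)/2}}
 \le C\tau^{-(1+\theta)/2}\omega(x_h).
\]
The last inequality uses the third property in \eqref{eq:weight} for $|y|\le1$
and the fourth for $|y|>1$. We conclude that
\begin{equation}\label{eq:kernel}
 |H(x)|\le C\tau^{-1/2}\omega(x_h),\qquad
 |H(x)-H(x')|\le C\tau^{-15/16}|x-x'|^{7/8}\omega(x_h).
\end{equation}

For $i,l\le2$, we have $\pa_3T_{il}=\pa_iT_{l3}$ and
$\pa_3T_{i3}=-\pa_i(I+T_{11}+T_{22})$. Every term of $P_\tau G$ and
$P_\tau\nabla_hp$ is therefore covered by \eqref{eq:gauss} or
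\eqref{eq:kernel}. This proves \eqref{eq:size}, in fact for all $t\in[1/4,1]$.

\step{Step 2. The third component.}
Let $0<s\le1$. Use
$(I-P_\tau)P_{s/2}=-\int_0^\tau\Delta_hP_{\rho+s/2}\dd\rho$ together with
\eqref{eq:gauss} and \eqref{eq:size}. This gives
\[
 |(I-P_\tau)P_sG|\le C\min\{s^{-1/2},\tau s^{-3/2}\}\,\omega .
\]
Apply Duhamel's formula to \eqref{eq:w} from time $1/4$. For $t\ge1/2$, the
initial term contributes at most $C\tau\omega^{1/2}$ to $(I-P_\tau)w(t)$, and
the integral at most $C\tau^{1/2}\omega$. On the other hand, \eqref{eq:div}
gives $\pa_3P_\tau w=-\Div_hP_\tau v$. Therefore
\[
 |(I-P_\tau)w(t)|\le C\tau^{1/2}\omega^{1/2},\qquad
 |\nabla P_\tau w(t)|\le C\tau^{-1/2}\omega^{1/2}.
\]
The choice $\tau=|x-x'|$ proves \eqref{eq:wholder} for $t=t'$. The time
increment is bounded by means of
\[
 w(t)-w(t')=(P_{t-t'}-I)w(t')+\int_{t'}^tP_{t-s}G(s)\dd s,\qquad t'<t .
\]

\step{Step 3. The pressure gradient.}
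By \eqref{eq:weight} and \eqref{eq:wholder},
$|w^2(t,x)-w^2(t,x')|\le C|x-x'|^{1/2}\omega(x_h)$. Apply \eqref{eq:gauss} to
this difference, and apply \eqref{eq:kernel} to the terms of $\Pi$. By
\eqref{eq:pressure}, their sum gives \eqref{eq:pholder}.
\end{proof}

\subsection{The averaged pressure gradient}

\begin{proposition}[Quadratic bound along characteristics]\label{prop:pressure}
Assume \eqref{eq:unit}. If $1/2\le\bar t-\sigma<\bar t\le1$, then
\[
 |R(\bar t,x,\sigma)|+|w(\bar t,x)-P_\sigma w(\bar t-\sigma,x)|
 \le C\omega(x_h).
\]
\end{proposition}

\begin{proof}
The bound for $w$ follows from \eqref{eq:w} and \eqref{eq:size}. Let $\Lambda$
be the supremum of $\sigma^{-1/4}|R(\bar t,x,\sigma)|$ over all admissible
$(\bar t,x,\sigma)$. It is finite because $\nabla p$ is bounded. Fix one such
triple, and put
\[
 U_s=u(\bar t-s,X_s),\qquad V_s=v(\bar t-s,X_s).
\]

\step{Step 1. Increments of the velocity along a path.}
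Let $n\ge1$, $\mu=1-2^{1-n}$ and $\mu\le\lambda\le1-2^{-n}$. We claim that
\begin{equation}\label{eq:increments}
 \int_0^\sigma\E|U_{\lambda s}-U_{\mu s}|^2\dd s\le C(1+\Lambda)2^{-n/4}.
\end{equation}
For $n=1$, this follows from $|U|\le1$. Let $n\ge2$, and put
$K(s)=\E|V_s|^2\in[0,1]$. For $0\le s_1\le s_2\le\sigma$, the Markov property
and \eqref{eq:ito} give
\[
 \E[V_{s_2}-V_{s_1}\mid\mathcal G_{s_1}]=R(\bar t-s_1,X_{s_1},s_2-s_1).
\]
It follows that
\begin{align*}
 \E|V_{s_2}-V_{s_1}|^2
 &=K(s_2)-K(s_1)-2\E\bigl[V_{s_1}\cdot(V_{s_2}-V_{s_1})\bigr]\\
 &\le K(s_2)-K(s_1)+2\Lambda(s_2-s_1)^{1/4}.
\end{align*}
The increment of $K$ is small after integration in time:
\[
 \int_0^\sigma\bigl(K(\lambda s)-K(\mu s)\bigr)\dd s
 =\frac1\lambda\int_0^{\lambda\sigma}K-\frac1\mu\int_0^{\mu\sigma}K
 \le\frac1\lambda\int_{\mu\sigma}^{\lambda\sigma}K\le2^{1-n}.
\]
This proves \eqref{eq:increments} for the horizontal components. By
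\eqref{eq:wholder} and $|w|\le1$, we have
$|w(t,x)-w(t',x')|^2\le C(|t-t'|+|x-x'|)$ for all $x,x'$. Since
$\E|X_{s_2}-X_{s_1}|\le C(s_2-s_1)^{1/2}$, the third component contributes at
most $C2^{-n/2}$.

\step{Step 2. Freezing the drift.}
Fix $0<s\le\sigma$, and write $H=\nabla_hp(\bar t-s,\cdot)$. For
$0<\tau\le s$, set
\[
 \Theta_s(\tau)=\E\,(P_\tau H)(X_{s-\tau}-\tau U_{s-\tau}).
\]
As $\tau\to0$, this tends to $\E H(X_s)$. By \eqref{eq:size} and
\eqref{eq:weight}, $|\Theta_s(s)|\le Cs^{-1/2}\omega(x_h)$.

Let $\tau=2^{-n}s$ with $n\ge1$. The increment $B_{s-\tau}-B_{s-2\tau}$ is
independent of $\mathcal G_{s-2\tau}$. Hence
\[
 \Theta_s(\tau)-\Theta_s(2\tau)=\E\bigl[P_\tau H(\xi)-P_\tau H(\xi')\bigr],
\]
where
\[
 \xi=X_{s-\tau}-\tau U_{s-\tau},\qquad
 \xi'=X_{s-2\tau}-2\tau U_{s-2\tau}+\sqrt2\,(B_{s-\tau}-B_{s-2\tau},0).
\]
By \eqref{eq:sde}, the noise cancels in the difference:
\[
 \xi'-\xi=\int_{s-2\tau}^{s-\tau}(U_{s'}-U_{s-2\tau})\dd s'
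           +\tau(U_{s-\tau}-U_{s-2\tau}).
\]
In particular, $|\xi-\xi'|\le4\tau\le1$. Put
$e_n(s)=\tau^{-1}(\E|\xi-\xi'|^2)^{1/2}$. Substituting $s'=\lambda s$ and
averaging \eqref{eq:increments} in $\lambda$, we find
\begin{equation}\label{eq:en}
 \int_0^\sigma e_n(s)^2\dd s\le C(1+\Lambda)2^{-n/4}.
\end{equation}
Since $|\xi_h-x_h|\le1+\sqrt2|B_{s-\tau}|$, \eqref{eq:weight} gives
$\E\,\omega(\xi_h)^2\le C\omega(x_h)^2$. Now \eqref{eq:pholder}, the
Cauchy--Schwarz inequality and Jensen's inequality yield
\[
 |\Theta_s(\tau)-\Theta_s(2\tau)|
 \le C\omega(x_h)\bigl(2^{n/16}s^{-1/16}e_n(s)^{7/8}+e_n(s)^{1/2}\bigr).
\]

\step{Step 3. Summation.}
H\"older's inequality gives
\[
 \int_0^\sigma s^{-1/16}e_n^{7/8}\dd s
 \le C\sigma^{1/2}\Bigl(\int_0^\sigma e_n^2\dd s\Bigr)^{7/16},\qquad
 \int_0^\sigma e_n^{1/2}\dd s
 \le\sigma^{3/4}\Bigl(\int_0^\sigma e_n^2\dd s\Bigr)^{1/4}.
\]
Sum the differences from Step~2 over $n$, integrate in $s$, and use
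\eqref{eq:en}. We obtain
\[
 |R(\bar t,x,\sigma)|\le C\omega(x_h)\sigma^{1/2}(1+\Lambda)^{1/2}
 \Bigl(1+\sum_{n\ge1}\bigl(2^{-3n/64}+2^{-n/16}\bigr)\Bigr).
\]
Since $\omega\le C$, this implies $\Lambda\le C(1+\Lambda)^{1/2}$, so
$\Lambda\le C$. Inserting this bound in the last display completes the proof.
\end{proof}

\section{Solvability under a vertical supremum bound}\label{sec:solvability}

\subsection{The a priori estimate}

For $u_0\in L^2_hL^\infty_3$ and $0<T\le\infty$, define
\[
 \cN_T(u_0)^2=\int_0^T
 \Bigl(t^{-1/2}\bigl\|P_t\bigl[(u_0^*)^{3/2}\bigr]\bigr\|_{L^2(\R^2)}\Bigr)^{4/3}
 \dd t .
\]
For $g$ on $\R^2$, the quantity $t^{-1/2}\|P_tg\|_2$ is bounded by
$Ct^{-1}\|g\|_1$ and by $t^{-1/2}\|g\|_2$. It thus defines a sublinear operator
of weak types $(1,1)$ and $(2,2)$. The Marcinkiewicz theorem at the exponent
$4/3$ gives
\begin{equation}\label{eq:N}
 \cN_\infty(u_0)\le C\|u_0\|_{L^2_hL^\infty_3},\qquad
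 \lim_{T\to0}\cN_T(u_0)=0 .
\end{equation}

\begin{proposition}[Estimate without vertical derivatives]\label{prop:apriori}
There is an absolute constant $c_*>0$ such that every smooth solution on
$[0,T]$ with $\cN_T(u_0)\le c_*$ satisfies
\begin{gather*}
 \sup_{0<t\le T}t\|u(t)\|_\infty^2+\int_0^T\|u\|_\infty^2\dd t
 \le C\cN_T(u_0)^2,\\
 \sup_{0\le t\le T}\|u(t)\|_{L^2_hL^\infty_3}\le C\|u_0\|_{L^2_hL^\infty_3}.
\end{gather*}
\end{proposition}

\begin{proof}
\emph{Step 1. The bootstrap quantity.}
With $m_t$ as in \eqref{eq:majorant}, set
\[
 \alpha(t)=t^{1/6}\|m_t\|_{L^3(\R^2)},\qquad
 \cA(t)^2=\sum_{k\ge0}\alpha(2^{-k}t)^2 .
\]
Apply the Sobolev embedding in $(t,x)$ on vertical cylinders. It shows that all
the functions $m_t$, $0<t\le T$, are dominated by one function in
$L^2\cap L^\infty$. Since $u$ is Lipschitz, $m_t(y)$ is continuous in $t$.
Hence $\cA$ is continuous on $(0,T]$ and tends to zero as $t\to0$.

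If $t/4\le s\le t$, then $m_t\ge|u(s,x)|$ on a disc of radius $\sqrt t$. Thus
\begin{equation}\label{eq:sup}
 \sqrt t\sup_{t/4\le s\le t}\|u(s)\|_\infty\le\alpha(t),\qquad
 \int_0^t\|u\|_\infty^2\dd s\le\cA(t)^2 .
\end{equation}
Fix $t$ with $\cA(t)\le1$, and put $t_k=2^{-k}t$. By \eqref{eq:sup}, each
rescaled solution $\sqrt{t_k}\,u(t_k\,\cdot,\sqrt{t_k}\,\cdot)$ satisfies
\eqref{eq:unit}. For $t_{k+1}\le t'<t''\le t_k$,
Proposition~\ref{prop:pressure} therefore gives
\begin{equation}\label{eq:scaled}
 |R(t'',x,t''-t')|+|w(t'',x)-P_{t''-t'}w(t',x)|
 \le C\sqrt{t_k}\,\omega_{t_k}(x_h).
\end{equation}

\step{Step 2. The horizontal position of a characteristic.}
Let $X$ solve \eqref{eq:sde} with $\bar t\le t$, and let $X^h$ be its
horizontal part. For $0\le\sigma\le\bar t$ and every Borel function $g\ge0$ on
$\R^2$,
\begin{equation}\label{eq:girsanov}
 \E\,g(X^h_\sigma)+P_\sigma g(x_h)
 \le C\bigl(P_\sigma[g^{3/2}](x_h)\bigr)^{2/3}.
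\end{equation}
For the second term, this is Jensen's inequality. For the first, put
$b_s=v(\bar t-s,X_s)/\sqrt2$ and
\[
 M=\exp\Bigl(\int_0^\sigma b_s\cdot\dd B_s
             -\frac12\int_0^\sigma|b_s|^2\dd s\Bigr).
\]
By \eqref{eq:sup}, $\int_0^\sigma|b_s|^2\dd s\le1/2$, so $\E M^{-2}\le e^{3/2}$.
Girsanov's theorem gives $\E[Mg(X_\sigma^h)^{3/2}]=P_\sigma[g^{3/2}](x_h)$.
H\"older's inequality with exponents $3/2$ and $3$ proves
\eqref{eq:girsanov}.

\step{Step 3. Iteration over dyadic times.}
Let $t/4\le\bar t\le t$ and $|x_h-y|\le\sqrt t$, and put
$\sigma_k=(\bar t-t_k)_+$. Use \eqref{eq:ito} with $\sigma=\bar t$, and divide
the time integral according to the intervals $[t_{k+1},t_k]$. The Markov
property and \eqref{eq:scaled} give
\[
 |v(\bar t,x)|\le\E\,u_0^*(X^h_{\bar t})
 +C\sum_{k\ge0}\sqrt{t_k}\,\E\,\omega_{t_k}(X^h_{\sigma_k}).
\]
The same division of Duhamel's formula for \eqref{eq:w} gives
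\[
 |w(\bar t,x)|\le P_{\bar t}u_0^*(x_h)
 +C\sum_{k\ge0}\sqrt{t_k}\,P_{\sigma_k}\omega_{t_k}(x_h).
\]
Apply \eqref{eq:girsanov} to every term. If $t/8\le\sigma\le t$, comparison of
the Gaussian kernels gives $P_\sigma g(x_h)\le CP_{2t}g(y)$ for all $g\ge0$.
This covers the initial term and all $k\ge3$. For $k\le2$, the same inequality
holds for $g=\omega_{t_k}^{3/2}$ and all $0\le\sigma\le t$. Indeed, both sides
are then comparable to $g(y)$, by the rescaled third property in
\eqref{eq:weight}. Taking the supremum over $(\bar t,x)$, we arrive at
\begin{equation}\label{eq:pointwise}
 m_t\le C\bigl(P_{2t}[(u_0^*)^{3/2}]\bigr)^{2/3}
 +C\sum_{k\ge0}\sqrt{t_k}\,\bigl(P_{2t}[\omega_{t_k}^{3/2}]\bigr)^{2/3}.
\end{equation}

\step{Step 4. Closure.}
Young's inequality gives
$\|\omega_{t_k}\|_{3/2}\le C\|m_{t_k}\|_3^2=Ct_k^{-1/3}\alpha(t_k)^2$. Take the
$L^3$ and $L^2$ norms in \eqref{eq:pointwise}, using
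$\|P_tg\|_2\le Ct^{-1/2}\|g\|_1$ and $\|P_tg\|_{4/3}\le Ct^{-1/4}\|g\|_1$. We
find
\begin{align}
 \alpha(t)&\le C\alpha_0(t)+C\sum_{k\ge0}2^{-k/6}\alpha(t_k)^2,
 \label{eq:alpha}\\
 \|m_t\|_2&\le C\|u_0^*\|_2+C\sum_{k\ge0}2^{-k/6}\alpha(t_k)^2,
 \label{eq:mL2}
\end{align}
where $\alpha_0(t)=t^{1/6}\|P_t[(u_0^*)^{3/2}]\|_2^{2/3}$. Since $\|P_tg\|_2$
is nonincreasing in $t$, we have $\sum_k\alpha_0(t_k)^2\le C\cN_T(u_0)^2$.

As $\cA(t_k)\le\cA(t)\le1$, inequality \eqref{eq:alpha} holds at each time
$t_k$. Taking the $\ell^2$ norm over these times gives
\[
 \cA(t)\le C_2\cN_T(u_0)+C_2\cA(t)^2\qquad\text{whenever }\cA(t)\le1 ,
\]
with an absolute constant $C_2$. If $c_*$ is small, continuity implies
$\cA(t)\le2C_2\cN_T(u_0)\le1$ on $(0,T]$. The two assertions follow from
\eqref{eq:sup}, and from \eqref{eq:mL2} and \eqref{eq:N}, respectively.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:solvability}}

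\begin{proof}[Proof of Theorem~\ref{thm:solvability}]
\emph{Step 1. Approximation.}
By \eqref{eq:N}, we can choose $T>0$ with $\cN_T(u_0)\le c_*$. If
$\|u_0\|_{L^2_hL^\infty_3}\le c_0$ and $c_0$ is small, every $T$ is admissible.
Let $u_0^n$ be obtained from $u_0$ by nonnegative horizontal and vertical
mollifiers $J_n^h$ and $J_n^3$. Then $(u_0^n)^*\le J_n^hu_0^*$, and Jensen's
inequality gives $\cN_T(u_0^n)\le\cN_T(u_0)$. By
Proposition~\ref{prop:apriori} and Lemma~\ref{lem:continuation}, the smooth
solutions $u^n$ exist on $[0,T]$. They satisfy \eqref{eq:main-sup} and
$\int_0^T\|u^n\|_\infty^2\dd t\le C$. If $u_0$ is smooth, we take $u_0^n=u_0$.

\step{Step 2. Vertical regularity.}
Apply Lemma~\ref{lem:dyadic}(i) to $u^n$. Since $s>0$, Young's inequality for
sequences gives
\[
 \sum_j2^{2js}|J_j|\le C_s\|u^n\|_\infty
 \|u^n\|_{H^{0,s}}\|\nabla_hu^n\|_{H^{0,s}} .
\]
Sum the energy identities for $\Delta_ju^n$ with the weights $2^{2js}$, and add
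the $L^2$ energy identity. Gronwall's inequality proves \eqref{eq:main-sob} for
$u^n$. Integrating each dyadic identity in time before summing, we also obtain
\begin{equation}\label{eq:tilde}
 \sum_j2^{2js}\sup_{0\le t\le T}\|\Delta_ju^n(t)\|_2^2
 \le C_s\|u_0\|_{H^{0,s}}^2 .
\end{equation}

\step{Step 3. Passage to the limit.}
The sequence $(u^n)$ is bounded in $L^2(0,T;H^{\min\{s,1\}})$. Since
$u^n\otimes u^n$ is bounded in $L^2(0,T;L^2)$, the sequence $(u^n_t)$ is
bounded in $L^2(0,T;H^{-1})$. By the Aubin--Lions lemma, a subsequence
converges in $L^2(0,T;L^2_{\rm loc})$ and in $C_w([0,T];L^2)$ to a weak
solution $u$. Lower semicontinuity preserves \eqref{eq:energy},
\eqref{eq:main-sup}, \eqref{eq:main-sob} and \eqref{eq:tilde}. For small data,
a diagonal argument gives one solution for all $T$.

Each $S_ju$ belongs to $L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$, and hence to
$C([0,T];L^2)$. By \eqref{eq:tilde}, $S_ju\to u$ in $H^{0,s}$ uniformly in
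time. This proves \eqref{eq:class}.

\step{Step 4. Uniqueness.}
We use the following result of Paicu \cite{Paicu}: two solutions of
\eqref{eq:NS} with the same datum coincide if both satisfy
$u\in L^\infty(0,T;H^{0,1/2})$ and $\nabla_hu\in L^2(0,T;H^{0,1/2})$. It rests
on an Osgood inequality for their difference in $H^{0,-1/2}$, which is restated
in \cite[Section~2]{BurqLiuZhang}. For $s\ge1/2$, it applies to the class
\eqref{eq:class}.
\end{proof}

\appendix

\section{Energy equality and comparison of solutions}\label{app:comparison}

The first lemma is a version of the classical $L^4$ criterion for energy
equality. See \cite{YeWeiWang} for criteria of this kind for \eqref{eq:NS}.

\begin{lemma}[Energy equality]\label{lem:equality}
A weak solution in $L^\infty(0,T;H^{0,1/2})$ satisfies \eqref{eq:energy} with
equality.
\end{lemma}

\begin{proof}
The Sobolev embeddings into $L^4(\R^2)$ and $L^4(\R)$, together with
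Minkowski's inequality, give
\[
 \|f\|_4^2\le C\bigl\||D_h|^{1/2}|D_3|^{1/4}f\bigr\|_2^2
 \le C\|\nabla_hf\|_2\|f\|_{H^{0,1/2}} .
\]
Hence $u\in L^4((0,T)\times\R^3)$ and $u_t\in L^2(0,T;H^{-1})$. Let $J$ be an
even mollifier in $x_3$. Then $J^2u\in L^2(0,T;H^1)$ is an admissible test
function. Put $c_J=\pa_3[J(u_3u)-u_3Ju]$. The nonlinear term in the energy
identity for $Ju$ is the space--time integral of
\[
 \sum_{i=1}^2J(u_iu)\cdot\pa_iJu-\tfrac12\pa_3u_3\,|Ju|^2-c_J\cdot Ju .
\]
By \eqref{eq:div}, $\pa_3u_3\in L^2$. The commutator lemma
\cite[Lemma~II.1]{DiPernaLions}, applied in $x_3$, shows that $c_J\to0$ in
$L^{4/3}$ as the mollification is removed. The integral therefore converges to
that of $-\frac12(\Div_hu_h+\pa_3u_3)|u|^2$, which vanishes.
\end{proof}

\begin{lemma}[Comparison with a smooth solution]\label{lem:weakstrong}
If $U$ is a smooth solution and $u$ is a Leray solution on $[0,T]$, then
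$r=u-U$ satisfies
\[
 \|r(t)\|_2^2+2\int_0^t\|\nabla_hr\|_2^2\dd s
 \le\|r(0)\|_2^2\exp\Bigl(2\int_0^t\|\nabla U\|_\infty\dd s\Bigr).
\]
\end{lemma}

\begin{proof}
Test the equation for $u$ with $U$, and combine the result with
\eqref{eq:energy} and the energy identity for $U$. The left side is then
bounded by $\|r(0)\|_2^2-2\int_0^t\ip{r\cdot\nabla U}{r}\dd s$. Gronwall's
inequality completes the proof.
\end{proof}

\begin{lemma}[Superposition of distant solutions]\label{lem:separation}
Let $U,W$ be smooth solutions on $[0,T]$, and put $W_y=W(\cdot-y)$. For large
$|y|$, the smooth solution $u$ with datum $U(0)+W_y(0)$ exists on $[0,T]$.
Moreover, $u-U-W_y\to0$ in $C([0,T];H^3)$ as $|y|\to\infty$.
\end{lemma}

\begin{proof}
The field $U+W_y$ solves \eqref{eq:NS} with the force
$F_y=U\cdot\nabla W_y+W_y\cdot\nabla U$. At each time, approximate $U$ and $W$
in $H^4$ by compactly supported fields. Dominated convergence then gives
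$F_y\to0$ in $L^1(0,T;H^3)$. The $H^3$ energy estimate for $r=u-U-W_y$ is
\[
 \frac{\dd}{\dd t}\|r\|_{H^3}
 \le C\bigl(\|U\|_{H^4}+\|W\|_{H^4}+\|r\|_{H^3}\bigr)\|r\|_{H^3}
 +\|F_y\|_{H^3},\qquad r(0)=0 .
\]
Gronwall's inequality and a continuity argument show that $r$ is small in $H^3$
for large $|y|$, as long as the solution exists in $[0,T]$. In particular,
$\|\nabla u\|_\infty$ stays bounded, and the solution exists on all of $[0,T]$.
\end{proof}

\medskip
\noindent\textbf{Declaration of AI usage.}
This manuscript, including its proofs, was written by an AI system.

\end{document}
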